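# Nonlocal quantum fields with prescribed scattering, and convergence of the sinh-Gordon bootstrap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Axiomatic nonlocal field theory replaces local commutativity by asymptotic commutativity on the test function space $S^0$. We show that in two space-time dimensions every factorizing S-matrix for one massive multiplet without bound states is realized by an asymptotically complete theory of this kind. Some of these S-matrices belong to no tempered Wightman theory and to no local net. For the sinh-Gordon S-matrix we prove more: the form factor series for all multipoint functions converge and define strictly local fields of Jaffe class.

## 1. Introduction

### Setting

Write $\hat f(p)=\int f(x)e^{ipx}dx$, and let $S^0$ be the space of functions with $\hat f\in C_c^\infty$. For a closed cone $C\subset\mathbb R^d$, the space $S^0(C)$ is the inductive limit, over $B>0$ and open cones $U\supset C\setminus\{0\}$, of the spaces of entire functions with finite norms
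$$\sup_{x,y}|h(x+iy)|(1+|x|)^Ne^{-B\operatorname{dist}(x,U)-B|y|},\qquad N=0,1,\dots \tag{1.1}$$
A functional on $S^0$ is *carried by* $C$ if it extends continuously to $S^0(C)$. We use Soloviev's theorem [1, Corollary 1] that a functional carried by two closed cones is carried by their intersection.

A *nonlocal Wightman theory* [1, 3] satisfies the Wightman axioms on $S^0$, including uniqueness and cyclicity of the vacuum, with locality replaced by *asymptotic commutativity*. This means that the matrix elements $\langle\Phi,[\phi_a(x),\phi_b(x')]\Psi\rangle$ are carried by $\mathbb K=\{(x,x'):(x-x')^2\ge0\}$.

Let $V=\mathbb C^D$. An *S-matrix* is a meromorphic function $S:\mathbb C\to\operatorname{End}(V\otimes V)$, without poles in $0\le\operatorname{Im}\zeta\le\pi$, such that:

- **(S1)** $S(\theta)^*=S(\theta)^{-1}=S(-\theta)$ for real $\theta$.
- **(S2)** $S_{12}(\zeta)S_{23}(\zeta+\zeta')S_{12}(\zeta')=S_{23}(\zeta')S_{12}(\zeta+\zeta')S_{23}(\zeta)$.
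- **(S3)** $S^{ab}_{cd}(i\pi-\zeta)=S^{bd}_{ac}(\zeta)$.

These are unitarity, the Yang–Baxter equation and crossing, in a self-conjugate basis. No growth condition is imposed. Examples include the $O(N)$ sigma model S-matrices and the "$T\bar T$" factors $e^{\pm ia\sinh\theta}$.

### Previous results

Scattering theory, the PCT theorem and the spin-statistics theorem have been extended to nonlocal fields [2, 5]. Soloviev [3] discusses the problem of deciding which nonlocal theories have the S-matrix of a local one. I know of no earlier example that does not. The standard examples are built from free fields, and the wedge-local deformations examined in [4] do not fully satisfy asymptotic commutativity.

Lechner [6] and Alazzawi–Lechner [7] construct local nets, nontrivial in sufficiently large regions, for classes of bounded scalar and diagonal S-matrices. Their result for the $O(N)$ models is conditional. Bostelmann and Cadamuro [8] give criteria for form factors to define closed local operators, and verify them for $S=-1$.

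The form factor programme [9] solves its equations model by model. For $T\bar T$-deformed models the resulting correlation series can diverge [12]. For the sinh-Gordon model, Kozlowski [10] proved convergence of the two-point series at spacelike separation. Kozlowski and Simon [11] derived the Wightman axioms *assuming* convergence of the multipoint series.

### New results

Space-time is $\mathbb R^2$, and $m>0$ is fixed.

**Theorem 1.** For every S-matrix $S$ there is a nonlocal Wightman theory of $D$ Hermitian scalar fields with mass spectrum $\{0,m\}\cup[2m,\infty)$. Its Haag–Ruelle states exist and are complete, and its scattering operator is the factorizing one with two-body matrix $S$.

By a *local theory* we mean a Poincaré covariant, positive-energy theory of tempered Bose Wightman fields, or such a Haag–Kastler net. We require an isolated mass shell of multiplicity one, connected to the vacuum by local operators.

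**Theorem 2.** For $a>0$, the S-matrix $e^{-ia\sinh\theta}$ is not the elastic two-body amplitude of any local theory.

So the nonlocal axioms allow scattering that locality forbids. In fact they allow almost any phase shift. The function $e^{iq(\sinh\theta)}$ is an S-matrix for every real odd entire $q$. By Carleman's approximation theorem, such phases approximate every continuous odd real function uniformly on $\mathbb R$.

Let $\mathcal J$ be the space of Schwartz functions with
$$\sup_p|\partial^\alpha\hat f(p)|\exp\big(N\log^4(2+|p|)\big)<\infty\quad\text{for all }\alpha,N.$$
It contains all compactly supported Gevrey functions, so fields on $\mathcal J$ are strictly localizable in Jaffe's sense.

**Theorem 3.** Let $0<b<1$ and
$$S(\theta)=\frac{\sinh\theta-i\sin\pi b}{\sinh\theta+i\sin\pi b}.$$
For the elementary field and all exponential fields of the sinh-Gordon bootstrap, the form factor series of every multipoint function converges on $\mathcal J$. These fields satisfy all Wightman axioms on $\mathcal J$, including exact local commutativity. The theory is asymptotically complete, with two-body matrix $S$.

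Nothing is claimed in higher dimensions. In Theorem 3, I do not prove temperedness or identify the theory with a Euclidean functional integral.

## 2. The form factor equations are always solvable

Capital letters $X,Y$ denote lists of rapidities, and a superscript $r$ reverses a list. Each rapidity carries one copy of $V$. Put $R_{a,b}=S(a-b)$, regarded as the map from the order $(a,b)$ to the order $(b,a)$. By (S1) and (S2), products of these maps give well-defined reordering maps. In particular, $R_{X,Y}$ takes $(X,Y)$ to $(Y,X)$.

Let $c=\sum_p e_p\otimes e_p$. Condition (S3) gives $S^{ab}_{cd}=S^{dc}_{ba}$ and
$$(R_{X,a}\otimes1)(v\otimes c)=(1\otimes R_{a+i\pi,X})(c\otimes v). \tag{2.1}$$
Equivalently, $R_{X,(a,a+i\pi)}(v\otimes c)=c\otimes v$: a pair $(a,a+i\pi)$ in the state $c$ passes freely through other variables.

Put $h_{ij}=e^{\zeta_i}+e^{\zeta_j}$ and
$$T_n=\{\operatorname{Im}\zeta_1\le\dots\le\operatorname{Im}\zeta_n\le\operatorname{Im}\zeta_1+2\pi\}.$$
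A *form factor system* is a sequence of meromorphic maps $F_n:\mathbb C^n\to V^{\otimes n}$ satisfying the equations of Karowski, Weisz and Smirnov [9]:

- **(F1)** $F(X,b,a,Y)=R_{a,b}F(X,a,b,Y)$.
- **(F2)** $F^{\mathbf p q}(X,a+2\pi i)=F^{q\mathbf p}(a,X)$.
- **(F3)** $F$ is invariant under a common shift of all variables.
- **(F4)** $F_n\prod_{i<j}h_{ij}$ is holomorphic near $T_n$.
- **(F5)** $2\pi i\operatorname{Res}_{b=a+i\pi}F(a,X,b)=\sum_pe_p\otimes F(X)\otimes e_p-(1\otimes R_{a+i\pi,X})(c\otimes F(X))$.

Define $F^{\dagger\mathbf p}(X)=\overline{F^{\mathbf p^r}(\bar X^r)}$. The identity $\overline{S^{ab}_{cd}(\bar\zeta)}=S^{ba}_{dc}(-\zeta)$ and (2.1) show that $F^\dagger$ is again a system.

**Proposition 4.** For each $v\in\mathbb R^D$ there is a system with $F=F^\dagger$, $F_1=v$, and $F_n=0$ for even $n$.

*Proof.* We construct $F_n$ from $F_{n-2}$, and at the end replace $F$ by $(F+F^\dagger)/2$.

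*Step 1: a vector bundle.* The group $G_n=\mathfrak S_n\ltimes(2\pi i\mathbb Z)^n$ acts on $\mathbb C^n$. It is generated by the adjacent transpositions $s_j$ and by $\rho(a,X)=(X,a+2\pi i)$. Its defining relations are those of $\mathfrak S_n$, together with $\rho s_{j+1}=s_j\rho$ and $\rho^2s_1=s_{n-1}\rho^2$.

The matrices in (F1) and (F2) respect these relations. They therefore define an action $(gf)(g\zeta)=M_g(\zeta)f(\zeta)$ on meromorphic functions, and (F1), (F2) say that $F_n$ is invariant. The action commutes with common shifts, and $M_{\rho^n}=1$.

The base of $T_n$ is a closed alcove of the affine reflection group generated by $s_1,\dots,s_{n-1}$ and $s_0=\rho^{-1}s_{n-1}\rho$, and $\rho$ preserves it. Hence every orbit meets $T_n$. If both $\zeta$ and $g\zeta$ lie in $T_n$, then $g$ is a power of $\rho$ times a product of reflections $s_j$ fixing $\operatorname{Im}\zeta$. In that case $M_g(\zeta)$ involves $S$ only at real arguments, so $M_g$ is holomorphic and invertible near $\zeta$.

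Let $\mathcal E_\zeta$ consist of the meromorphic germs $f$ such that $M_gf$ is holomorphic, where $g\zeta\in T_n$. By the last paragraph this does not depend on $g$. The closed alcoves are locally finite, so $\mathcal E=M_g^{-1}(\mathcal O\otimes V^{\otimes n})$ throughout a neighbourhood of $\zeta$. Thus $\mathcal E$ is an equivariant holomorphic vector bundle, and it descends to the Stein manifold $(\mathbb C/2\pi i\mathbb Z)^n$. For invariant $F_n$, condition (F4) says that $F_n\prod h_{ij}$ is a holomorphic section of $\mathcal E$.

Consider a generic point of a set defined by equations $\zeta_j-\zeta_i=i\pi$ for disjoint pairs $i<j$. There $\mathcal E$ consists of the ordinary holomorphic germs. Indeed, a shortest sequence of reflections taking the point into $T_n$ never exchanges the two members of a pair, so all factors $S$ have generic arguments.

*Step 2: the polar parts.* Use coordinates $(a,b,X)$ and put $u=b-a-i\pi$. On $H=\{u=0\}$ let $\mathsf r=c\otimes F_{n-2}(X)$. The stabilizer of $H$ is generated by $G_{n-2}$, acting on $X$, and by
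$$\kappa(a,b,X)=(b,a+2\pi i,X).$$
The map $\kappa$ commutes with $G_{n-2}$ and sends $u$ to $-u$.

The map $f\mapsto c\otimes f$ commutes with $G_{n-2}$. This is clear for transpositions. The cyclic move of $X$ is obtained by moving $x_1$ in front of the pair and applying $\rho$, so there it follows from (2.1). Hence $\mathsf r$ is $G_{n-2}$-invariant. Since $\kappa^2\in\rho^nG_{n-2}$, also $\kappa^2\mathsf r=\mathsf r$.

After reordering, (F5) prescribes along $H$ the polar part
$$\frac{\kappa\mathsf r-\mathsf r}{2\pi i\,u}. \tag{2.2}$$
This is invariant under the stabilizer of $H$. Its translates by $G_n$ therefore define invariant polar parts on all the hypersurfaces $H_e=\{h_e=0\}$ of the torus, where $e=\{i,j\}$.

Moreover, $\mathsf r\prod_{3\le i<j}h_{ij}$ is a holomorphic section of $\mathcal E|_H$. By invariance it suffices to check this where
$$\operatorname{Im}a\le\operatorname{Im}x_1\le\dots\le\operatorname{Im}x_{n-2}\le\operatorname{Im}a+2\pi.$$
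There $X\in T_{n-2}$. We reach $T_n$ by moving $b$ past the $x_j$ with $\operatorname{Im}x_j\le\operatorname{Im}b$. The resulting factors $S(b-x_j)$ have arguments in the physical strip, so they are holomorphic.

*Step 3: compatibility.* Multiply the polar part along $H_e$ by $\prod_{e'}h_{e'}$. By Step 2 this gives a holomorphic section $q_e$ of $\mathcal E|_{H_e}$. We claim that $q_e=q_{e'}$ on $H_e\cap H_{e'}$.

If $e$ and $e'$ share one index, both sections vanish there, again by Step 2. Otherwise we may take $e=\{1,2\}$ and $e'=\{3,4\}$. By (F5) for $F_{n-2}$, the iterated residue of (2.2) is
$$(2\pi i)^{-2}(\kappa-1)(\kappa'-1)(c\otimes c\otimes F_{n-4}),$$
where $\kappa'$ acts on the second pair. Exchanging the pairs fixes $c\otimes c\otimes F_{n-4}$ by (2.1), and interchanges the commuting maps $\kappa,\kappa'$. So the two iterated residues agree, which proves the claim.

*Step 4: extension.* Suppose a global section $Q$ agrees with $q_{e'}$ on some of the $H_{e'}$, and consider a further $H_e$. The corresponding functions $h_{e'}|_{H_e}$ have simple zeros on pairwise distinct irreducible hypersurfaces. By Step 3, $q_e-Q|_{H_e}$ is divisible by their product. Extend the quotient to the torus by Cartan's Theorem B, multiply it by that product, and add the result to $Q$.

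After finitely many steps, $Q/\prod h_e$ has all the prescribed polar parts. Average it over $\mathfrak S_n$ and over the circle of common imaginary shifts. The average satisfies (F1)–(F5), with (F3) following by analyticity. ∎

## 3. The fields

### Kernels

For $|X|=k$ and $|Y|=l$, define $K(X|Y):V^{\otimes l}\to V^{\otimes k}$ by
$$K^{\mathbf p}_{\mathbf q}(X|Y)=F^{\mathbf p\mathbf q^r}(X,Y^r+i\pi)=F^{\mathbf q^r\mathbf p}(Y^r-i\pi,X). \tag{3.1}$$
By (F1) and $S^{ab}_{cd}=S^{dc}_{ba}$, this kernel intertwines reorderings of $X$ and of $Y$. Near real points its only singularities are simple poles at $y_j=x_i$. By (F5) and (2.1),
$$2\pi i\operatorname*{Res}_{y=x}K(x,X|y,Y)=1\otimes K(X|Y)-R_{X,x}\big(K(X|Y)\otimes1\big)R_{x,Y}. \tag{3.2}$$

Let $\Gamma$ bound the $\varepsilon$-neighbourhood of $[-L,L]$, with $\varepsilon$ so small that no other singularities of the kernels or of the factors $S$ occur. Apply Cauchy's formula successively in $y_1,\dots,y_l$. The right side of (3.2) has no further pole involving $x$. Hence, inside $\Gamma$,
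$$K(X|Y)=\sum_{\mathcal M}\prod_{(i,j)\in\mathcal M}\frac1{y_j-x_i}\ \oint_\Gamma\operatorname{Res}_{\mathcal M}K(X|W)\prod_{j\text{ unmatched}}\frac{dw_j}{2\pi i(w_j-y_j)}. \tag{3.3}$$
Here $\mathcal M$ runs over partial matchings between $X$ and $Y$, and the contour integrals are holomorphic in $(X,Y)$. By (3.2), $(2\pi i)^{|\mathcal M|}\operatorname{Res}_{\mathcal M}K$ is a signed sum of $2^{|\mathcal M|}$ terms. Each term is the kernel of the unmatched variables, composed with at most $(k+l)^2$ factors $S$.

In each term of (3.3), every variable occurs in at most one singular denominator. Boundary values therefore exist with an independent sign $\pm i0$ for each $y_j$. Substituting $y_j=x_i+u_j$ shows that they map $C_c^\infty$ continuously to $C^\infty$.

### Operators

Let $\mathcal H=\bigoplus\mathcal H_n$, where $\mathcal H_n$ consists of the functions in $L^2(\mathbb R^n,V^{\otimes n})$ obeying (F1), with squared norm $\|\cdot\|_{L^2}^2/n!$. Translations act by $e^{iP_Xx}$, where $P_X=m\sum_j(\cosh x_j,\sinh x_j)$, and boosts shift the rapidities. This representation has a unique vacuum $\Omega$ and the spectrum stated in Theorem 1.

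Let $\mathcal D\subset\mathcal H$ consist of the finite sequences of smooth compactly supported functions. Let $\Sigma$ be the sum of the unitary operators by which $\mathfrak S_n$ acts. Then $\langle\Phi,\Sigma\xi\rangle=(\Phi,\xi)_{L^2}$ for $\Phi\in\mathcal H_n$.

Let $K^\pm_{kl}(f)$ be the operator with kernel $K(X|Y\pm i0)\hat f(P_X-P_Y)$. As in the expansions of [8], put
$$A(f)\Psi=\sum_{k,l,r}\frac1{k!\,l!\,r!}\,\Sigma\,\big(K^-_{kl}(f)\otimes1_r\big)\Psi_{l+r}. \tag{3.4}$$
For $f\in S^0$ and $\Psi\in\mathcal D$, the output has bounded energy. Since $m>0$, **the sum is finite**. Thus $A(f)\mathcal D\subset\mathcal D$, with continuous dependence on $f$. The field is covariant by (F3), and $F^\dagger$ gives the adjoint field.

**Lemma 5.** One also has
$$A(f)\Psi=\sum_{k,l,r}\frac1{k!\,l!\,r!}\,\Sigma\,\big(1_r\otimes K^+_{kl}(f)\big)\Psi_{r+l}. \tag{3.5}$$

*Proof.* Let $\Phi\in\mathcal D$, and set
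$$a(r',l',k,l,r)=\big(\Phi,(1_{r'}\otimes\tilde K\otimes1_r)\Psi\big)_{L^2}.$$
Here $\tilde K$ has kernel $K(X|Y'+i0,Y-i0)\hat f(P_X-P_{Y'}-P_Y)$, with $|X|=k$, $|Y'|=l'$ and $|Y|=l$.

Change the sign of $i0$ in one variable $y$ lying between $Y'$ and $Y$. By (3.3), the jump is $2\pi i\sum_i\delta(y-x_i)\operatorname{Res}_{y=x_i}K$. Insert (3.2), and absorb the reordering maps using the symmetry of $\Phi$ and $\Psi$. This gives
$$a(r',l',k,l+1,r)-a(r',l'+1,k,l,r)=k\big[a(r'+1,l',k-1,l,r)-a(r',l',k-1,l,r+1)\big].$$
Consequently the polynomial
$$\sum\frac{t^{r'+l'}(1-t)^{l+r}}{r'!\,l'!\,k!\,l!\,r!}\,a(r',l',k,l,r)$$
has zero derivative in $t$. Its values at $t=0$ and $t=1$ are the matrix elements of (3.4) and (3.5). ∎

## 4. Asymptotic commutativity

Let $A,A'$ be the fields of two systems, and let $\Phi,\Psi\in\mathcal D$. The formal locality argument of Kirillov and Smirnov (see [9]) shifts an infinite contour by $i\pi$. That is not allowed here, because we have no growth bounds. We use compact contours instead.

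### The two products

Use (3.4) for $A$ and (3.5) for $A'$. A term of $\langle\Phi,A(f)A'(g)\Psi\rangle$ is
$$\frac{\big((K^-_{kl}(f)\otimes1_r)^*\Phi,\ \Sigma(1_{r'}\otimes K'^+_{k'l'}(g))\Psi\big)_{L^2}}{k!\,l!\,r!\,k'!\,l'!\,r'!}.$$
The vectors on the two sides of $\Sigma$ are invariant under $\mathfrak S_l\times\mathfrak S_r$ and $\mathfrak S_{r'}\times\mathfrak S_{k'}$ respectively. The double cosets are represented by the block exchanges $(\beta,\delta,\gamma,\alpha')\to(\beta,\gamma,\delta,\alpha')$, where $l=|\beta|+|\gamma|$ and $r'=|\beta|+|\delta|$. Such a coset has
$$\frac{l!\,r!\,r'!\,k'!}{|\beta|!\,|\gamma|!\,|\delta|!\,|\alpha'|!}$$
elements. Therefore, as functionals on $S^0(\mathbb R^4)$,
$$\langle\Phi,A(x)A'(x')\Psi\rangle=\sum_n\frac1{n!}\int_{\mathbb R^n}I_n(\gamma;x,x')\,e^{iP_\gamma(x'-x)}d\gamma, \tag{4.1}$$
where
$$\begin{aligned}I_n=\sum\int&\frac{d\alpha\,d\alpha'\,d\beta\,d\beta'\,d\delta}{|\alpha|!\,|\alpha'|!\,|\beta|!\,|\beta'|!\,|\delta|!}\;e^{i(P_\alpha-P_\beta)x+i(P_{\alpha'}-P_{\beta'})x'}\\&\times\Phi(\alpha,\delta,\alpha')^*\,K(\alpha|\beta-i0,\gamma-i0)\,R_{\delta,\gamma}\,K'(\gamma,\alpha'|\beta'+i0)\,\Psi(\beta,\delta,\beta').\end{aligned} \tag{4.2}$$
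Identity factors are omitted. The sum is over the lengths of the five lists, which are bounded in terms of $\Phi$ and $\Psi$.

**Lemma 6.** Let $\mathbf 1=(1,\dots,1)$. The function $I_n$ extends continuously to $\gamma\in\mathbb R^n-i[0,\pi]\mathbf 1$, holomorphically in the direction $\mathbf 1$. Replacing $\mathbb R^n$ by $\mathbb R^n-i\pi\mathbf 1$ in (4.1) gives $\langle\Phi,A'(x')A(x)\Psi\rangle$. For $z\in\mathbb C^4$,
$$|I_n(\gamma;z)|\le C(1+|z|)^{N_0}e^{B_0|\operatorname{Im}z|},$$
where $C$ is locally uniform in $\gamma$, and $B_0$ depends only on the supports of $\Phi$ and $\Psi$.

*Proof.* For $-\pi<\operatorname{Im}\gamma<0$, the form factors in (4.2) have arguments in the tubes of (F4), and no pole involves $\gamma$. The arguments of $R_{\delta,\gamma}$ lie in the physical strip. This gives holomorphy.

Near $\operatorname{Im}\gamma=0$, insert (3.3) for both kernels. Each singular denominator contains its own variable from $\alpha$ or $\beta'$. Integrating over these variables gives a function that is smooth up to the boundary.

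Near $\operatorname{Im}\gamma=-\pi$, put $\gamma'=\gamma^r+i\pi$. By (3.1), the two kernels become $K(\alpha,\gamma'|\beta)$ and $K'(\alpha'|\gamma',\beta')$, with the indices belonging to $\gamma$ transposed. Applying (S3) to each factor gives
$$(R_{\delta,\gamma})^{\mathbf c\,\mathbf d'}_{\mathbf d\,\mathbf e}=(R_{\gamma',\delta})^{\mathbf d'\mathbf e^r}_{\mathbf c^r\mathbf d}.$$
So the operator in (4.2) tends to
$$K'(\alpha'|\gamma'+i0,\beta'+i0)\,R_{\gamma',\delta}\,K(\alpha,\gamma'|\beta-i0),$$
and continuity follows as before. Also $P_\gamma=-P_{\gamma'}$. This is exactly what the double coset computation gives for $A'A$.

Finally, $I_n$ is the Fourier transform of a distribution with fixed compact support and locally bounded order. This gives the estimate. ∎

### Extension of the commutator

**Proposition 7.** The functional $\mathcal C=\langle\Phi,[A(x),A'(x')]\Psi\rangle$ is carried by $\mathbb K$.

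*Proof.* Write $\xi=x'-x=(v-u,\,v+u)$, so that the right wedge is $W=\{u,v>0\}$. Let $C_R=\{(x,x'):\xi\notin W\}$. It suffices to show that $C_R$ carries $\mathcal C$. Exchanging the fields then gives the mirror cone, and the intersection of the two cones is $\mathbb K$.

Let $E_B$ be defined by the norms (1.1) with $C_R$ in place of $U$. The space $S^0(C_R)$ maps continuously into $\varinjlim E_B$. We construct compatible continuous extensions of $\mathcal C$ to the spaces $E_B$.

The terms with $n=0$ cancel in the commutator. For $n\ge1$, write $\gamma=\gamma_0+\sigma\mathbf 1$, where $\gamma_0$ is real and $P_{\gamma_0}=(M,0)$. Then $d\gamma=d\nu(\gamma_0)\,d\sigma$ for a smooth measure $\nu$. We have $M\ge nm$, and the sets $\{M\le\Lambda\}$ are compact. On the strip $-\pi\le\operatorname{Im}\sigma\le0$,
$$e^{iP_\gamma\xi}=e^{-i\lambda u+i\mu v},\qquad\lambda=Me^\sigma,\quad\mu=Me^{-\sigma},\qquad\operatorname{Im}\lambda\le0\le\operatorname{Im}\mu.$$

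For $h\in E_B$, put $\chi(u,v)=2\int_{\mathbb R^2}(I_nh)(x,x+\xi)\,dx$. This function is entire in $(u,v)$. By Lemma 6,
$$|\chi|\le C\|h\|\,(1+|\operatorname{Re}u|+|\operatorname{Re}v|)^{-3}\,e^{\tau(\min(\operatorname{Re}u,\operatorname{Re}v)_++|\operatorname{Im}u|+|\operatorname{Im}v|)}. \tag{4.3}$$
The constant $C$ and the seminorm are locally uniform in $\gamma$. The number $\tau$ depends only on $B$ and $B_0$.

We recall a classical fact about the Borel transform. Let $\psi$ be entire of exponential type at most $2\tau$ and integrable on a ray $\omega\mathbb R_+$. Then, for $|\lambda|>2\tau$ and $\operatorname{Im}(\lambda\omega)\le0$,
$$\int_{\omega\mathbb R_+}e^{-i\lambda u}\psi(u)\,du=\mathcal B\psi(\lambda):=\sum_j\psi^{(j)}(0)(i\lambda)^{-j-1}. \tag{4.4}$$
One integrates termwise deep in the half-plane and continues analytically.

On the two boundary lines of the strip define
$$\chi_{\rm out}=\iint_{W^c}e^{-i\lambda u+i\mu v}\chi\,du\,dv.$$
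On the part of the strip where $|\lambda|>2\tau$ define
$$\chi_{\rm in}=\int_0^\infty e^{i\mu v}\,\mathcal B[\chi(\cdot,v)](\lambda)\,dv.$$
Both integrals converge by (4.3). Where $|\mu|>2\tau$, define $\chi_{\rm in}$ with the roles of the two variables exchanged. On the overlap, (4.4) shows that both definitions equal the double Borel series. Hence $\chi_{\rm in}$ is continuous on the region $Me^{|\operatorname{Re}\sigma|}>2\tau$ of the strip, and holomorphic in $\sigma$ in its interior.

On the boundary lines within this region,
$$\chi_{\rm out}=-\chi_{\rm in}. \tag{4.5}$$
To see this, suppose $|\lambda|>2\tau$ and use (4.4). For $v>0$, the integral over $u<0$ is $-\mathcal B\chi$. For $v\le0$, the integral over all real $u$ is $\mathcal B\chi-\mathcal B\chi=0$. The case $|\mu|>2\tau$ is symmetric.

Choose $\Lambda>2\tau$. For $M\le\Lambda$, orient clockwise the boundary of the rectangle $Me^{|\operatorname{Re}\sigma|}\le\Lambda$ in the strip, and set
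$$\tilde{\mathcal C}(h)=\sum_{1\le n\le\Lambda/m}\frac1{n!}\int_{M\le\Lambda}d\nu\left[\int_{\text{horizontal sides}}\chi_{\rm out}\,d\sigma-\int_{\text{vertical sides}}\chi_{\rm in}\,d\sigma\right]. \tag{4.6}$$
The sum is finite and the integrals are over compact sets, so $\tilde{\mathcal C}$ is continuous on $E_B$.

By (4.5), increasing $\Lambda$ changes (4.6) by integrals of $\chi_{\rm in}$ around rectangles in which it is holomorphic. These vanish. So $\tilde{\mathcal C}(h)$ is independent of $\Lambda$, and hence of $B$.

If $h\in S^0$, then $\chi_{\rm in}$ is the ordinary integral over $W$, which is holomorphic in the whole strip. Cauchy's theorem turns the bracket in (4.6) into the horizontal integral of $\chi_{\rm out}+\chi_{\rm in}$. By (4.5) and Lemma 6, $\tilde{\mathcal C}(h)=\mathcal C(h)$. ∎

## 5. Scattering: proof of Theorem 1

Let $\phi_a$ be the field given by Proposition 4 with $F_1=e_a$. It remains to compute the scattering states and to prove that $\Omega$ is cyclic.

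Take $\hat f$ compactly supported in $\{q^0>0,\ 0<q^2<4m^2\}$. Put
$$\omega(q)=\sqrt{m^2+(q^1)^2},\qquad\varphi(q)=q^0-\omega(q),\qquad\hat f_t=e^{it\varphi}\hat f.$$
Let $\operatorname{Vel}f$ be the set of velocities $q^1/\omega(q)$ on $\operatorname{supp}\hat f$, and let $\psi(\theta)=\hat f(P_\theta)e_a$. On vectors with fixed support, $\phi_a(f_t)$ is polynomially bounded in $t$ in the seminorms of $\mathcal D$.

Suppose $\operatorname{Vel}f$ lies strictly below all velocities $\tanh\theta_j$ occurring in $\Psi\in\mathcal D$. We claim that, in $\mathcal D$,
$$\phi_a(f_t)\Psi=\Sigma(\psi\otimes\Psi_n)/n!+O(t^{-\infty})\qquad(t\to+\infty) \tag{5.1}$$
when $\Psi=\Psi_n$ has $n$ particles.

Among the terms of (3.4) with $l=0$, the support of $\hat f$ leaves only $k=1$. This is the main term. For $l\ge1$, on the support of the integrand,
$$\partial_{y_1}\varphi(P_X-P_Y)=m\cosh y_1\,\big(q^1/\omega(q)-\tanh y_1\big)<0.$$
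Insert (3.3). Away from a pole in $y_1$, non-stationary phase gives rapid decay. Near a pole, a smooth change of variable reduces the $y_1$-integral to
$$\int e^{-its}\frac{\eta(s)}{s-i0}\,ds,\qquad\eta\in C_c^\infty.$$
This is $O(t^{-\infty})$, because the Fourier transform of $(s-i0)^{-1}$ vanishes for $t>0$. The same estimates hold after differentiation in the other variables. This proves (5.1).

Iterating, for $\operatorname{Vel}f_1<\dots<\operatorname{Vel}f_n$ we get
$$\lim_{t\to+\infty}\phi_{a_1}(f_{1,t})\cdots\phi_{a_n}(f_{n,t})\Omega=\Sigma(\psi_1\otimes\dots\otimes\psi_n).$$
With the inequalities reversed, the same argument gives
$$\lim_{t\to-\infty}\phi_{a_n}(f_{n,t})\cdots\phi_{a_1}(f_{1,t})\Omega=\Sigma(\psi_n\otimes\dots\otimes\psi_1).$$

The order of the factors is immaterial. If $\operatorname{Vel}f<\operatorname{Vel}g$ and $t\to+\infty$, non-stationary phase gives $f_t\otimes g_t=O(t^{-\infty})$ in $E_B$ for large $B$. For fixed supports, (4.6) is bounded by finitely many derivatives of $\Phi$ and $\Psi$. So the commutator decays rapidly in a negative Sobolev norm, and by interpolation with the polynomial bounds it does so in $\mathcal D$. The case $t\to-\infty$ is symmetric.

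An element of $\mathcal H_n$ is determined by its arbitrary $L^2$ restriction to $\theta_1<\dots<\theta_n$. Hence both families of limits are total. This proves asymptotic completeness and cyclicity.

The overlap of the two families is given by the reordering map that reverses $n$ variables. This is the factorizing scattering operator. For $n=2$ it is $S(\theta_2-\theta_1)$ with $\theta_2>\theta_1$. ∎

## 6. Proof of Theorem 2

The S-matrix $e^{-ia\sinh\theta}$ produces a time advance that grows with energy. The conflict between time advances and locality is familiar in physics [15]. We turn it into an estimate.

Suppose a local theory has this amplitude. Choose a local operator whose one-particle wave function is smooth and nonzero at rapidity $1$; this can be arranged by averaging over boosts. Smear its translates with $f_t$, where $\hat f$ is supported near, and is nonzero at, the momentum of rapidity $1$. Call the result $B^t$. Then $B^t\Omega=\psi$ is a one-particle vector independent of $t$.

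Let $B^t_\pm(s)$ be $B^t$ translated by $(0,s)$ and then boosted by $\pm\beta$. For large $\beta$ and $\tau$, consider
$$\Psi_t=B_+^t(\tau)B_-^t(-\tau)\Omega,\qquad t\ge0.$$
Its derivative is $[\dot B^t_+(\tau),B^t_-(-\tau)]\Omega$.

Up to an error $O((\tau+t)^{-\infty})$ in every Schwartz seminorm, $f_t$ is supported within distance $\varepsilon(\tau+t)$ of $\{t\}\times t\operatorname{Vel}f$. For small fixed $\varepsilon$, the differences $\xi$ between points of the two translated and boosted regions satisfy
$$\xi^1\pm\xi^0\ge c\,e^\beta(\tau+t).$$
The regions are therefore spacelike separated. Boosts cost at most $e^{N_0\beta}$, for a fixed $N_0$, by temperedness; for a net they cost nothing. Thus $\|\dot\Psi_t\|\le C_Ne^{N_0\beta}(\tau+t)^{-N}$ for every $N$.

By the standard frame independence of Haag–Ruelle limits, $\Psi_t$ tends to the outgoing state $\Psi^{\rm out}$ of its two one-particle vectors. Treating $t\le0$ in the same way, we obtain
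$$\Psi^{\rm out}\approx B^0_+(\tau)B^0_-(-\tau)\Omega,\qquad\Psi^{\rm in}\approx B^0_+(-\tau)B^0_-(\tau)\Omega,$$
with errors $O(e^{N_0\beta}\tau^{-\infty})$.

The operators $B_+^0(\tau)^*$ and $B_+^0(-\tau)$ commute up to an error of the same size. Also $B_+^0(\tau)^*B_-^0(\tau)\Omega=0$, because its momentum is spacelike. Hence
$$\langle\Psi^{\rm out},\Psi^{\rm in}\rangle=O(e^{N_1\beta}\tau^{-\infty}) \tag{6.1}$$
for a fixed $N_1$.

On the other hand, the assumed amplitude gives
$$\langle\Psi^{\rm out},\Psi^{\rm in}\rangle=\iint e^{-ia\sinh(2\beta+s-s')}\,e^{2im\tau(\sinh s-\sinh s')}\,|\psi(s)\psi(s')|^2\,ds\,ds'.$$
Put $\lambda=ae^{2\beta}/2$ and choose $2m\tau=\lambda/\cosh1$. Up to a term tending to zero in $C^\infty$, the phase is $\lambda$ times
$$-e^{s-s'}+\frac{\sinh s-\sinh s'}{\cosh1}.$$
This function is stationary at $(1,1)$, with Hessian determinant $-\tanh^21\ne0$. If $\operatorname{supp}\psi$ is small enough, stationary phase shows that the overlap has modulus asymptotic to $c/\lambda$ with $c>0$. This contradicts (6.1). ∎

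## 7. The sinh-Gordon model: proof of Theorem 3

### The form factors

Put $s=\sin\pi b$. The minimal form factor [13] is, for $0<\operatorname{Im}z<2\pi$,
$$\mathfrak f(z)=\exp\Big(-\int_0^\infty g(\omega)\cos\omega(i\pi-z)\,d\omega\Big),\qquad g(\omega)=\frac{4\sinh\frac{\pi b\omega}2\,\sinh\frac{\pi(1-b)\omega}2\,\sinh\frac{\pi\omega}2}{\omega\sinh^2\pi\omega}.$$
It continues meromorphically and satisfies
$$\mathfrak f(z)=S(z)\mathfrak f(-z)=\mathfrak f(2\pi i-z),\qquad\mathfrak f(z)\mathfrak f(z+i\pi)=\frac{\sinh z}{\sinh z+is}. \tag{7.1}$$

For signs $\epsilon,\epsilon'$ put
$$w_{\epsilon\epsilon'}(z)=\mathfrak f(z)\Big(1+\frac{i(\epsilon'-\epsilon)s}{2\sinh z}\Big).$$
This equals $\mathfrak f(z)$ for equal signs and $1/\mathfrak f(z+i\pi\epsilon')$ for opposite signs. Following [14], define
$$F_n(\zeta)=\big(2\pi s\,\mathfrak f(i\pi)\big)^{-n/2}\sum_{\epsilon\in\{\pm1\}^n}p\Big(\sum_j\epsilon_j\Big)\prod_{i<j}w_{\epsilon_i\epsilon_j}(\zeta_j-\zeta_i). \tag{7.2}$$
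We allow any weight with $|p(j)|\le C^{1+|j|}$. Up to normalization, $p(j)=e^{i\alpha j}$ gives the exponential fields and $p(j)=j\sin(\pi j/2)$ gives the elementary field. The adjoint system has weight $\overline{p(-j)}$.

Conditions (F1)–(F4) follow from (7.1). For (F5), note that
$$2\pi i\operatorname*{Res}_{z=i\pi}w_{-\epsilon,\epsilon}=2\pi s\,\mathfrak f(i\pi)\,\epsilon,$$
and that $w_{-\epsilon,\epsilon'}(z)\,w_{\epsilon',\epsilon}(i\pi-z)$ equals $1$ for $\epsilon=1$ and $S(z)$ for $\epsilon=-1$. So Sections 3 and 4 apply to all these fields, and Section 5 applies to the elementary field.

### The main estimate

**Proposition 8.** Let $L\ge1$ and $n=k+l+2$. As an operator from $L^2([-L,L]^l)$ to $L^2([-L,L]^k)$,
$$\|K^\pm_{kl}(f)\|\le\|f\|_{L^1}\exp\Big(Cn\log(nL)-c\,\frac{(k-l)^2}{L^3}\Big). \tag{7.3}$$
The constants $C,c>0$ do not depend on $k,l,L$.

The Coulomb gas viewpoint and the cubic scale appear in Kozlowski's two-point analysis [10]. We treat incoming variables as negative charges and use Onsager's method of smearing charges.

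*Proof.* By the integral formula and (7.1), there is $\varepsilon_0\in(0,1)$ such that
$$\log|\mathfrak f(z)/z|,\qquad\log|\mathfrak f(z\pm i\pi)|,\qquad\log|S(z)|$$
have bounded gradients on $|\operatorname{Im}z|\le\varepsilon_0$. Put $\delta=\varepsilon_0/n$, $\varepsilon=\delta/n$ and $\eta=\varepsilon/n$. Use this $\varepsilon$ for the contour $\Gamma$ in (3.3).

*Step 1: charges.* Let $X\in[-L,L]^k$ and $W\in\Gamma^l$, and consider one product from (7.2) in $K(X|W)$. Call the variables $z_j$, and put $t_j=\operatorname{Re}z_j$. Give $z_j$ the charge $q_j=1$ if it belongs to $X$ and $q_j=-1$ if it belongs to $W$. Call $q_j\epsilon_j$ its colour.

With $z=\pm(z_i-z_j)$, the factor of a pair is
$$\mathfrak f(z)^{q_iq_j}\quad\text{for equal colours},\qquad\mathfrak f(z\pm i\pi)^{-q_iq_j}\quad\text{for different colours}.$$
Define
$$u(t)=-\log|\mathfrak f(t+i\delta)|=\int_0^\infty g(\omega)\cosh\big((\pi-\delta)\omega\big)\cos\omega t\,d\omega,$$
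$$v(t)=-\log|\mathfrak f(t\pm i\pi)|=\int_0^\infty g(\omega)\cos\omega t\,d\omega,$$
$$G(z)=\frac12\log\frac{|z|^2+\delta^2}{|z|^2+\eta^2}=\int_0^\infty\frac{e^{-r\eta^2}-e^{-r\delta^2}}{2r}\,e^{-r|z|^2}dr.$$
The function $G$ is positive definite on $\mathbb C$, and $u(0)+G(0)\le C\log n$.

The gradient bounds give, with $t=\operatorname{Re}z$,
$$-\log|\mathfrak f(z\pm i\pi)|=v(t)+O(1/n),$$
$$-\log|\mathfrak f(z)|=u(t)+G(z)+\tfrac12\log(1+\eta^2/|z|^2)+O(1/n).$$
The last logarithm is nonnegative. For opposite charges it is $O(n^{-2})$, because then $|z|\ge\varepsilon$.

Sum over pairs and add the diagonal terms, at a cost of $Cn\log n$. Then discard the nonnegative contribution of $G$. Let $\mu_\pm(\omega)$ be the sum of $q_je^{i\omega t_j}$ over each colour, and let $\mu=\mu_++\mu_-$. We obtain
$$\begin{aligned}Cn\log n-\log\Big|\prod w\Big|&\ge\frac12\int_0^\infty g\Big[\cosh\big((\pi-\delta)\omega\big)\big(|\mu_+|^2+|\mu_-|^2\big)-2\operatorname{Re}\mu_+\bar\mu_-\Big]d\omega\\&\ge\frac14\int_0^\infty g\,\big[\cosh\big((\pi-\delta)\omega\big)-1\big]\,|\mu|^2d\omega\ \ge\ c\,\mathcal N,\end{aligned}$$
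where
$$\mathcal N=\int_0^n\frac{\omega^2}{(1+\omega)^3}\,|\mu(\omega)|^2d\omega.$$
The last step uses $g>0$ on $[0,\infty)$, $g\sim2e^{-\pi\omega}/\omega$ at infinity, and $\delta n\le1$.

*Step 2: the total charge.* Choose a real $\vartheta\in C_c^\infty$ equal to $1$ on $[-2,2]$, with $\int\vartheta=0$. Then
$$k-l=\sum_jq_j\vartheta(t_j/L)=\frac1{2\pi}\int L\hat\vartheta(L\omega)\,\overline{\mu(\omega)}\,d\omega.$$
The region $|\omega|>n$ contributes $O(1)$, since $|\mu|\le n$. Because $\hat\vartheta(0)=0$,
$$\int_0^\infty L^2|\hat\vartheta(L\omega)|^2\,\frac{(1+\omega)^3}{\omega^2}\,d\omega\le CL^3.$$
Cauchy–Schwarz gives $(k-l)^2\le C+CL^3\mathcal N$. Summing over the signs in (7.2),
$$|K(X|W)|\le\exp\big(Cn\log n-c(k-l)^2/L^3\big). \tag{7.4}$$

*Step 3: the operator norm.* Removing matched pairs does not change $k-l$, and Steps 1 and 2 apply to the smaller kernels with the same $n$. Each factor $S$ in a residue has modulus at most $e^{C\varepsilon}$. So (7.4) also holds for every $\operatorname{Res}_{\mathcal M}K(X|W)$.

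For fixed $\mathcal M$ and $W$, the operator in (3.3) is a tensor product followed by multiplication by this residue. The tensor factors are:

- operators with kernels $(y-x\pm i0)^{-1}$, of norm at most $2\pi$;
- functionals with kernels $(w-y)^{-1}$, of norm at most $\sqrt{2L}/\varepsilon$;
- constant functions of the unmatched $x_i$, of norm $\sqrt{2L}$.

There are at most $n^n$ matchings, and $\Gamma$ has length $O(L)$. All these contributions are absorbed in $e^{Cn\log(nL)}$. Finally, the factor $\hat f(P_X-P_Y)$ averages unitary conjugates of the operator against $f$, which costs $\|f\|_{L^1}$. ∎

### Convergence

Let $A_1,\dots,A_N$ be fields of the form (7.2). Suppose each $\hat f_i$ is supported in $|p|\le2^{J+1}$. In the product $A_N(f_N)\cdots A_1(f_1)\Omega$, every intermediate rapidity lies in $[-L,L]$, with $L=J+C_N$.

Let $0=n_0,n_1,\dots,n_N$ be the intermediate particle numbers, and let $n$ be their maximum. Then $\sum_i(n_i-n_{i-1})^2\ge n^2/N$. The number of terms and the factorials from (3.4) contribute at most $e^{C_N(n+1)\log(n+2)}$. By (7.3), the sum of the norms of all terms is at most
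$$\prod_i\|f_i\|_{L^1}\sum_n\exp\Big(C_N(n+1)\log\big((n+2)L\big)-\frac{cn^2}{NL^3}\Big)\le e^{C_N'L^4}\prod_i\|f_i\|_{L^1}. \tag{7.5}$$

A dyadic partition in momentum space writes each $f\in\mathcal J$ as $\sum_jf_{(j)}$, with $f_{(j)}\in S^0$. For every $R$, we have $\|f_{(j)}\|_{L^1}\le\|f\|_R\,e^{-Rj^4}$ for a continuous seminorm $\|\cdot\|_R$.

By (7.5), the series for $A_N(f_N)\cdots A_1(f_1)\Omega$ converges absolutely and defines a continuous multilinear map $\mathcal J^N\to\mathcal H$. Covariance and the adjoint relations extend by continuity. The adjoint relations and cyclicity show that the operators $A(f)$ are well defined on the span of these vectors.

### Locality

Let $\mathcal C_n$ be the contribution of $I_n$ to the commutator in Section 4. For the systems (7.2), $I_n$ and its derivatives in $(x,x')$ grow at most polynomially in $(\gamma,x,x')$ on the closed strip. Near the two boundary lines this follows from (3.3), taking $L$ of the order of $1+|\gamma|$, since $\varepsilon$ does not depend on $L$. Away from those lines, all factors involving $\gamma$ are bounded together with their derivatives.

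Hence $\mathcal C_n$ is a tempered distribution. Take a smooth test function compactly supported in $\{x'-x\in W\}$. Its integral against $I_ne^{iP_\gamma(x'-x)}$ decays faster than any power of $|\lambda|+|\mu|$ throughout the strip. The whole contour may therefore be shifted by $-i\pi$, and $\mathcal C_n$ vanishes on that test function.

Now let $f,g\in\mathcal J$. The lists in (4.2) other than $\gamma$ have bounded length. So (7.3) gives, with $L=\max(j,j')+C$,
$$|\mathcal C_n(f_{(j)}\otimes g_{(j')})|\le\|f_{(j)}\|_{L^1}\|g_{(j')}\|_{L^1}\exp\Big(C(n+1)\log\big((n+2)L\big)-\frac{cn^2}{L^3}\Big).$$
The sum over $n,j,j'$ converges absolutely. For $\Phi,\Psi$ generated from $\Omega$ with test functions in $S^0$, it follows that
$$\langle\Phi,[A(f),A'(g)]\Psi\rangle=\sum_n\mathcal C_n(f\otimes g).$$
Each term vanishes when $\operatorname{supp}g$ lies spacelike to the right of $\operatorname{supp}f$. Exchanging the fields treats the left. Gevrey partitions of unity and continuity then give local commutativity on the whole domain.

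Section 5, applied to the elementary field, gives cyclicity, asymptotic completeness and the scattering operator. ∎

## References

1. M. A. Soloviev, *Two classes of generalized functions used in nonlocal field theory*, Theor. Math. Phys. 147 (2006).
2. M. A. Soloviev, Theor. Math. Phys. 121 (1999) 1377.
3. M. A. Soloviev, *Nonlocal extension of the Borchers classes of quantum fields*, arXiv:math-ph/0112053.
4. M. A. Soloviev, *Wedge locality and asymptotic commutativity*, arXiv:1312.5656.
5. O. Steinmann, Commun. Math. Phys. 18 (1970) 179.
6. G. Lechner, *Construction of quantum field theories with factorizing S-matrices*, Commun. Math. Phys. 277 (2008) 821.
7. S. Alazzawi, G. Lechner, *Inverse scattering and locality in integrable quantum field theories*, arXiv:1608.02359.
8. H. Bostelmann, D. Cadamuro, arXiv:1402.6127 and arXiv:1806.00269.
9. M. Karowski, P. Weisz, Nucl. Phys. B139 (1978) 455; F. A. Smirnov, *Form Factors in Completely Integrable Models of Quantum Field Theory*, World Scientific, 1992.
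10. K. K. Kozlowski, *On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions*, Invent. Math. 233 (2023).
11. K. K. Kozlowski, A. Simon, arXiv:2502.03894 and arXiv:2511.10800.
12. O. A. Castro-Alvaredo, S. Negro, F. Sailis, arXiv:2305.17068 and arXiv:2306.01640.
13. A. Fring, G. Mussardo, P. Simonetti, Nucl. Phys. B393 (1993) 413.
14. V. Brazhnikov, S. Lukyanov, Nucl. Phys. B512 (1998) 616; H. Babujian, M. Karowski, J. Phys. A35 (2002) 9081.
15. A. Adams, N. Arkani-Hamed, S. Dubovsky, A. Nicolis, R. Rattazzi, JHEP 10 (2006) 014.
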